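\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Form}{\operatorname{Form}}
\newcommand{\rC}{\widetilde{C}_*}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dquot}{/\hspace{-3pt}/}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
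\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{The pseudoisotopy stable range in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the map from the pseudoisotopy space of a compact simply connected spin manifold of even dimension $d\geq 8$ to its stable pseudoisotopy space is $(d-4)$-connected. This is about three times the range of Igusa's stability theorem, and it was previously known only rationally. The proof combines the twisted homology of general linear groups with embedding calculus, Morlet's lemma of disjunction, and a theorem of B. Botvinnik and N. Perlmutter.
\end{abstract}

\maketitle

\section{Introduction}
Algebraic K-theory enters the study of diffeomorphism groups through pseudoisotopies. For a compact smooth $d$-manifold $M$, let $P(M)$ be the group of diffeomorphisms of $M\times I$ that are the identity near $M\times 0\cup \partial M\times I$. Multiplying with an interval and straightening corners defines the stabilization map
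$$\sigma\colon P(M)\rightarrow P(M\times I).$$
The colimit $\cP(M)$ of the spaces $P(M\times I^r)$ is described by Waldhausen's theorem \cite{WJR},
\begin{equation}\label{eq:wald}
\cP(M)\simeq \Omega^2\Wh(M),\qquad A(M)\simeq Q(M_+)\times \Wh(M),
\end{equation}
where $Q=\Omega^\infty\Sigma^\infty$. To apply this to $M$ itself one needs to know how connected the map $P(M)\rightarrow \cP(M)$ is. The standard estimate is from \cite{I}.

\begin{theorem}[Igusa]\label{thm:igusa}
The map $\sigma$ is $k$-connected if $d\geq \max(2k+7,3k+4)$.
\end{theorem}

Hatcher \cite{H} and Igusa \cite{I} both speculated that the true range is considerably larger than $d/3$. Rationally this has been confirmed. Krannich \cite{K} compared $BP(D^{2n})$ with $\Omega K(\ZZ)$ through degree about $2n$, rationally and at primes that are large in relation to $n$. Krannich and Randal-Williams \cite{KRW} determined the rational stable range for disks. Goodwillie, Krannich and Kupers \cite{GKK} deduced that it equals $d-4$ for all simply connected spin manifolds of dimension $d>9$. See \cite{LM} for solid tori. To our knowledge, Theorem \ref{thm:igusa} has remained the best integral estimate, even for disks.

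We show that the bound $d-4$ holds integrally in even dimensions.

\begin{theorem}\label{thm:main}
Let $M$ be a compact simply connected spin manifold of even dimension $d\geq 8$. Then the map
$$P(M)\rightarrow \cP(M)$$
is $(d-4)$-connected. In particular, $\pi_iP(M)\cong \pi_{i+2}\Wh(M)$ for $i\leq d-5$.
\end{theorem}

For example, the known homotopy groups of $\Wh(*)$ \cite{R,BlM} give
$$\pi_iP(D^{10})=0,\ \ZZ/2,\ 0,\ \ZZ,\ 0,\ \ZZ/2\qquad\text{for } i=0,\ldots,5.$$
Theorem \ref{thm:igusa} reaches the last of these groups only from dimension $22$ on.

\begin{remark}\label{rmk:odd}
In odd dimensions we obtain less. For odd $d\geq 9$, Theorem \ref{thm:main} applied to $D^{d-1}$ shows that $\pi_iP(D^d)\rightarrow \pi_i\cP(D^d)$ is onto for $i\leq d-5$, and split onto for $i\leq d-6$. We do not prove that it is injective in this range.
\end{remark}

The proof rests on the method by which Berglund and Madsen \cite{BM} studied the manifolds $M_g=\#^g(S^n\times S^n)$. They approach the moduli space from an arithmetic group through a chain of fibrations, the first of which brings in the homotopy self-equivalences. The homology of each fiber is expressed through tensor powers of the middle homology group, so the twisted homology of the arithmetic group controls the outcome. Morlet's lemma then shows that the pseudoisotopies come from a disk.

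Weiss \cite{We2} and Randal-Williams \cite{RW} realized that one may solve for the disk once the stable homology of the moduli space is known. Krannich \cite{K} carried this out for the handlebodies
$$V_g=\natural^g(S^n\times D^{n+1}),\qquad \partial V_g=M_g,$$
whose stable homology is given by \cite{BP}. His paper is the closest predecessor of ours. Framed handlebodies and embedding calculus are used rationally in \cite{KRW}, and the relation between handlebodies and $A(*)$ goes back to Waldhausen \cite{Wa}.

Let $\cM_g$ be the moduli space of framed manifolds diffeomorphic to $V_g$, and let $Y_g$ be the corresponding space for the interior of $V_g$. There is a homotopy fibration
\begin{equation}\label{eq:fib}
BP(M_g)\rightarrow \cM_g\rightarrow Y_g.
\end{equation}
Our main calculation says that for large $g$ the map $Y_g\rightarrow A(*)$ is an isomorphism on integral homology, onto that of one component, in degrees below $2n-1$. Given this, we compare \eqref{eq:fib} with the fibration $\Omega\Wh(*)\rightarrow QS^0\rightarrow A(*)$.

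The difficulty in working integrally is that the homology groups of the fibers contain symmetric powers and Frobenius twists, and the twisted homology of $\GL_g(\ZZ)$ with such coefficients need not vanish. We therefore never pass to these homology groups. We keep the chain complexes of the fibers and write them in terms of homotopy orbits of tensor powers. For tensor powers of non-zero weight there is an integral vanishing theorem, and vanishing is inherited by homotopy orbits.

\section{Twisted homology of homotopy self-equivalences}\label{sec:2}
We fix $n\geq 4$ and write $X_g=\vee^gS^n$. In this section we compare $B\aut(X_g)$, the classifying space of the monoid of homotopy self-equivalences, with the general linear groups of $\ZZ$ and of the sphere spectrum $\Sph$.

All spaces below depend on $g$ and map to $B\GL_g(\ZZ)$. Let $H$ be the local system pulled back from the standard module $\ZZ^g$, and put
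$$H^{a,b}=H^{\otimes a}\otimes (H^\vee)^{\otimes b}.$$
We call $a-b$ the \emph{weight} of $H^{a,b}$. \emph{When we say that a homology group vanishes, we mean that it vanishes for all sufficiently large $g$.} The bound on $g$ may depend on the degree and on the coefficients. Each deduction will involve only finitely many such groups.

\subsection{General linear groups}
We need the following consequence of theorems of Scorichenko and Pirashvili.

\begin{theorem}\label{thm:GL}
If $a\neq b$, then $\HH_i(\GL_g(\ZZ);H^{a,b})=0$ for every $i$.
\end{theorem}

\begin{proof}
By twisted homological stability \cite{Dw,vdK} we may pass to the colimit over $g$. Let $\mathbf{F}$ be the category of finitely generated free abelian groups. Scorichenko's theorem \cite{FP,Dj} provides, for each polynomial bifunctor $B$ on $\mathbf{F}$, a spectral sequence
$$\HH_p(\GL_\infty(\ZZ);\HH_q(\mathbf{F};B))\Rightarrow \operatorname{colim}_g\HH_{p+q}(\GL_g(\ZZ);B(\ZZ^g,\ZZ^g)).$$
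In our case $\HH_*(\mathbf{F};B)=\operatorname{Tor}_*^{\mathbf{F}}((T^b)^\vee,T^a)$, where $T^a$ is the $a$-th tensor power functor. This is zero by Pirashvili's vanishing lemma. Indeed, suppose $a>b$; the other case is symmetric. The adjunction between sum and diagonal turns the group into a Tor group over $\mathbf{F}^a$. Its first argument is a sum of functors, each independent of some variable, and its second argument is zero whenever one variable is zero.
\end{proof}

\subsection{Local systems of chain complexes}
A local system on a space $B$ is a homotopy coherent functor on $B$, with values in chain complexes of abelian groups or in pointed spaces. Tensor products, fibers and equivariant mapping spaces are derived. A complex or spectrum is \emph{$k$-connective} if its homology or homotopy vanishes below degree $k$, and $[s]$ shifts degrees up by $s$. We write $C_*$ for integral chains.

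Consider the condition that $\HH_i(B;\cN)=0$ for $i<k$. It holds if $\cN$ is $k$-connective. It is preserved by extensions and by tensoring with a constant abelian group. If a finite group $\Gamma$ acts on $\cN$, the condition passes from $\cN$ to $\cN_{h\Gamma}$, because
$$C_*(B;\cN_{h\Gamma})\simeq C_*(B;\cN)_{h\Gamma}.$$
We use these facts without further mention.

We also use the Goodwillie tower of $\Sigma^\infty\Omega^\infty$ \cite{G2,AK}. If $R$ is a $c$-connective spectrum with $c\geq 1$, then $\rC(\Omega^\infty R)$ maps naturally to a tower with layers
\begin{equation}\label{eq:tower}
\big(C_*(R)^{\otimes j}\big)_{h\Sigma_j},\qquad j\geq 1,
\end{equation}
and the map to the $j$-th stage has $(j+1)c$-connective fiber.

Let $f\colon Y\rightarrow B$ be a map of connected spaces with connected homotopy fibers. For $y\in Y$, let $F_y$ be the homotopy fiber over $f(y)$, pointed by $y$, and let
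$$L_y=\Omega F_y\simeq \operatorname{hofib}(\Omega_yY\rightarrow \Omega_{f(y)}B).$$
This is a local system $L$ of pointed spaces on $Y$. In our applications $Y$ and $B$ are spaces of objects, and $L_y$ is the homotopy fiber of a map between automorphism spaces.

\begin{lemma}\label{lem:descent}
Let $\cT$ be a local system of abelian groups on $B$. Suppose that
$$\HH_i(Y;\cT\otimes \rC(L)^{\otimes j})=0\qquad\text{whenever } j\geq 1 \text{ and } i+j+1<k.$$
Then $\HH_i(B,Y;\cT)=0$ for $i<k$.
\end{lemma}

\begin{proof}
Let $\cI$ be the local system on $B$ given by the fiber of the augmentation from the chains on the fibers of $f$ to $\ZZ$. Put $A_p=C_*(B;\cT\otimes\cI^{\otimes p})[p]$. There are cofiber sequences
$$C_*(Y;\cT\otimes\cI^{\otimes p})[p]\rightarrow A_p\rightarrow A_{p+1},$$
and the one for $p=0$ identifies $A_1$ with $C_*(B,Y;\cT)$.

The pullback of $\cI$ to $Y$ is $\rC(F_y)$. Since $F_y\simeq BL_y$ naturally, the bar construction filters it with quotients $\rC(L)^{\otimes j}[j]$, $j\geq 1$. For $p\geq 1$ the left hand term is therefore filtered by complexes $C_*(Y;\cT\otimes\rC(L)^{\otimes j})[j+p]$ with $j\geq 1$, so it is $k$-connective. As $A_p$ is $k$-connective for $p\geq k$, so is $A_1$.
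\end{proof}

We say that a space $B$ satisfies (O) if
\begin{equation*}
\HH_i(B;H^{a,b})=0\quad\text{for $i<n$ and all odd weights $a-b$.}\tag{O}
\end{equation*}
The source of an $n$-connected map satisfies (O) if and only if the target does.

We call $f\colon Y\rightarrow B$ \emph{cubic} if it is $n$-connected and there is a map of local systems
$$\rC(L)\rightarrow \cN_{h\Gamma}$$
with $(2n-2)$-connective fiber, of the following kind. The group $\Gamma$ is finite. The only homology of $\cN$ below degree $2n-2$ lies in degree $n-1$, and it is isomorphic to some $H^{a,b}$ with $a+b=3$. No condition is placed on the action of $\Gamma$.

\begin{lemma}\label{lem:cubic}
If $f\colon Y\rightarrow B$ is cubic and $B$ satisfies {\rm (O)}, then $Y$ satisfies {\rm (O)}, and $\HH_i(B,Y;H^{a,b})=0$ for $i<2n$ and all even weights $a-b$.
\end{lemma}

\begin{proof}
The first claim holds because $f$ is $n$-connected. For the second we apply Lemma \ref{lem:descent} with $k=2n$. If $j\geq 2$, then $\rC(L)^{\otimes j}$ is $(2n-2)$-connective, which suffices. For $j=1$ we need $\HH_i(Y;H^{a,b}\otimes\cN)=0$ for $i\leq 2n-3$. This is the homology of $Y$ in degree $i-n+1<n$ with coefficients of odd weight, so it vanishes by (O).
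\end{proof}

\subsection{The sphere spectrum}
Let $B\GL_g(\Sph)$ be the space of spectra $E$ equivalent to a wedge of $g$ copies of $\Sph$. It maps to $B\GL_g(\ZZ)$ by $E\mapsto \pi_0E$.

\begin{proposition}\label{prop:sphere}
If $a\neq b$, then $\HH_i(B\GL_g(\Sph);H^{a,b})=0$ for every $i$.
\end{proposition}

\begin{proof}
For the map $B\GL_g(\Sph)\rightarrow B\GL_g(\ZZ)$, the space $L_E$ is the identity component of $\Omega^\infty\End(E)$. Subtracting the identity gives a natural equivalence
$$L_E\simeq\Omega^\infty R,\qquad R=\tau_{\geq 1}\Sph\wedge \End(E).$$
The homology groups of $C_*(R)^{\otimes l}$ are of the form $H^{l,l}\otimes A$ with $A$ constant, and they lie in degrees at least $l$.

Suppose the proposition holds for all $i<k$ and all non-zero weights. By \eqref{eq:tower}, the homology of $B\GL_g(\Sph)$ with coefficients in $H^{a,b}\otimes \rC(L)^{\otimes j}$ then vanishes below degree $k$. Lemma \ref{lem:descent} shows that the relative homology with coefficients in $H^{a,b}$ vanishes in degree $k+1$. Hence $\HH_k(B\GL_g(\Sph);H^{a,b})$ injects into $\HH_k(\GL_g(\ZZ);H^{a,b})$, which is zero.
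\end{proof}

\subsection{Wedges of spheres}
We regard $B\aut(X_g)$ as the space of spaces $X\simeq X_g$, and we map it to $B\GL_g(\Sph)$ by
\begin{equation}\label{eq:EX}
X\mapsto E_X=\Sigma^{-n}\operatorname{hofib}(\Sigma^\infty X_+\rightarrow \Sph).
\end{equation}
Thus $H=\HH_n(X)$.

\begin{theorem}\label{thm:aut}
The space $B\aut(X_g)$ satisfies {\rm (O)}, and
$$\HH_i(B\GL_g(\Sph),B\aut(X_g);H^{a,b})=0$$
for $i<2n$ and all even weights. In particular, $\HH_i(B\aut(X_g);H^{a,b})=0$ for $i<2n-1$ if the weight is even and non-zero.
\end{theorem}

\begin{proof}
We first show that the map $B\aut_*(X_g)\rightarrow B\GL_g(\Sph)$ from the pointed self-equivalences is cubic. On automorphism spaces it is given by
$$\Map_*(X,X)\rightarrow \Map_*(X,QX),$$
which is $(n-1)$-connected by the Freudenthal theorem. So the map of classifying spaces is $n$-connected.

The second Goodwillie approximation $X^{(2)}$ of the identity functor sits in a natural fibration sequence
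$$X^{(2)}\rightarrow QX\rightarrow QD_2X,\qquad D_2X=(X\wedge X)_{h\Sigma_2},$$
and $X\rightarrow X^{(2)}$ is $(3n-2)$-connected \cite{G2}. Hence $L_X$ maps by a $(2n-2)$-connected map to a fiber of $\Map_*(X,X^{(2)})\rightarrow \Map_*(X,QX)$. This fiber is a space of paths in $\Map_*(X,QD_2X)$, and the identity of $X$ provides one such path. So it is naturally equivalent to $\Omega^\infty R$, where
$$R=\Sigma^{-1}F(X,\Sigma^\infty D_2X)$$
and $F(-,-)$ is the function spectrum. The spectrum $R$ is $(n-1)$-connective, and
$$C_*(R)\simeq \cN_{h\Sigma_2},\qquad \cN=\widetilde{C}^*(X)\otimes\rC(X)^{\otimes 2}[-1]\simeq H^{2,1}[n-1].$$
By \eqref{eq:tower}, the composite $\rC(L_X)\rightarrow \rC(\Omega^\infty R)\rightarrow C_*(R)$ has $(2n-2)$-connective fiber. This proves that the map is cubic. Proposition \ref{prop:sphere} and Lemma \ref{lem:cubic} now give the pointed version of the theorem.

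The map $B\aut_*(X_g)\rightarrow B\aut(X_g)$ has fiber $X_g$. It is $n$-connected, so $B\aut(X_g)$ satisfies (O). Its relative homology in degree $i$ with coefficients in $H^{a,b}$ is
$$\HH_{i-n-1}(B\aut(X_g);H^{a+1,b}),$$
which vanishes for $i\leq 2n$ if $a-b$ is even. The exact sequence of the triple gives the second claim, and Proposition \ref{prop:sphere} gives the last.
\end{proof}

\section{Embedding calculus and open handlebodies}\label{sec:3}
In this section $V=V_g$ and $U$ is its interior. We factor the map $Y_g\rightarrow B\aut(X_g)$ as
\begin{equation}\label{eq:chain}
Y_g\rightarrow Y_g'\rightarrow Z_g\rightarrow B\aut(X_g).
\end{equation}
The space $Y'_g$ remembers the configuration space of two points in $U$, and $Z_g$ remembers the intersection form. The first two maps will be cubic, and the third will be treated directly.

\subsection{Framed handlebodies}
Let $\Fr(V)$ be the space of framings of the tangent bundle, and set
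$$\cM_g=\Fr(V)\dquot\Diff(V),\qquad Y_g=\Fr(U)\dquot\Diff(U).$$
The groups carry the weak $C^\infty$-topology, and diffeomorphisms of $V$ are taken to be products near the boundary. Both spaces are connected, since $V$ has an orientation reversing diffeomorphism and $\pi_nSO(n+1)\rightarrow\pi_nSO(2n+1)$ is onto.

We recall the standard argument for \eqref{eq:fib}. Let $V_0\subset U$ be the complement of an open collar in $V$. By isotopy extension, the restriction maps
$$\Diff(V)\rightarrow \Emb(V_0,U)\leftarrow \Diff(U)$$
are fibrations. By the h-cobordism theorem, the image of each consists of the embeddings that are homotopy equivalences. The fiber of the first map is $P(M_g)$. The fiber of the second is the group of diffeomorphisms of $M_g\times[0,\infty)$ fixed near the boundary, which is contracted by translating to infinity. Hence there is a homotopy fibration
\begin{equation}\label{eq:fib2}
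BP(M_g)\rightarrow B\Diff(V)\rightarrow B\Diff(U),
\end{equation}
and \eqref{eq:fib} is its pullback to $Y_g$.

It also follows that the loop space of $Y_g$ at a framed manifold $U$ is the space of homotopy invertible elements in $\Emb^{fr}(U,U)$. This is the space of self-embeddings together with a path from the pulled back framing to the given one.

\subsection{Configuration spaces}
Let $U[k]$ be the Fulton--MacPherson compactification of the space of $k$ ordered points in $U$. The framing identifies $\partial U[2]$ with $U\times S^{2n}$, where $\Sigma_2$ acts antipodally on the sphere.

For a space $X$, let $\mathcal{K}_X$ be the $\infty$-category of factorizations
\begin{equation}\label{eq:fact}
X\times S^{2n}\rightarrow K\rightarrow X\times X,
\end{equation}
in spaces with a $\Sigma_2$-action, of the map $X\times S^{2n}\rightarrow X\xrightarrow{\Delta}X\times X$. Define $Y_g'$ to be the component of $(U,U[2])$ in the space of pairs $(X,K)$ with $K\in\mathcal{K}_X$. We write $\partial K=X\times S^{2n}$. For each point of $Y'_g$ the space $K$ is simply connected, and
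\begin{equation}\label{eq:po}
K\cup^h_{\partial K}X\rightarrow X\times X
\end{equation}
is an equivalence.

Let $T_k$ be the $k$-th stage of the embedding calculus tower for $\Emb^{fr}(U,U)$. Since $U$ has dimension $2n+1$ and handle dimension $n$, the results of Goodwillie, Klein and Weiss take the following form.

\begin{theorem}[\cite{We1,GW,GK}]\label{thm:calc}
\leavevmode
\begin{enumerate}
\item[(i)] The map $\Emb^{fr}(U,U)\rightarrow T_k$ is $(k-1)(n-1)$-connected.
\item[(ii)] $T_2$ is the space of maps $U\rightarrow U$ together with an extension to a self-map of the diagram \eqref{eq:fact} for $K=U[2]$.
\item[(iii)] The fiber of $T_3\rightarrow T_2$ over the identity is the space of $\Sigma_3$-equivariant sections, trivial over $\partial U[3]$, of a local system $\Theta$ of pointed spaces on $U[3]$. The value of $\Theta$ at a configuration $S$ is the total homotopy fiber of the cube $S'\mapsto \Emb(S',U)$, $S'\subseteq S$.
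\end{enumerate}
\end{theorem}

These descriptions are natural in $U\in Y_g$. This is visible in the model of $T_k$ as a derived space of maps between the truncated right modules $U[\bullet]$ over the Fulton--MacPherson operad, see \cite{T,BW}.

Let $\Delta\subset U^k$ be the fat diagonal. The chain complex of $(U[k],\partial U[k])$ is equivariantly equivalent to that of $(U^k,\Delta)$, hence to that of $(X_g^k,\Delta)$. The last pair is a free relative $\Sigma_k$-complex of dimension $kn$, and $U[k]$ is simply connected. So the next lemma applies to $(U[k],\partial U[k])$ with $e=kn$.

\begin{lemma}\label{lem:sections}
Let $\Gamma$ be a finite group and $(K,\partial K)$ a pair of $\Gamma$-spaces. Assume that $(K_{h\Gamma},\partial K_{h\Gamma})$ is equivalent to a finite CW pair and has no cohomology with local coefficients above degree $e\geq 1$. Let $\Psi$ be an equivariant local system of pointed $(e+n-2)$-connected spaces on $K$, and let $L$ be its space of equivariant sections that are trivial over $\partial K$. Then $L$ is $(n-2)$-connected, and there is a natural map
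$$\rC(L)\rightarrow C^*(K,\partial K;\rC(\Psi))_{h\Gamma}$$
with $(2n-2)$-connective fiber.
\end{lemma}

\begin{proof}
Let $R$ be the spectrum of equivariant sections of $\Sigma^\infty\Psi$ relative to $\partial K$. By obstruction theory, $L$ is $(n-2)$-connected and $R$ is $(n-1)$-connective. The map $\Psi\rightarrow Q\Psi$ is $(2e+2n-3)$-connected, so $L\rightarrow\Omega^\infty R$ is $(2n-2)$-connected. By \eqref{eq:tower}, the map $\rC(L)\rightarrow C_*(R)$ has $(2n-2)$-connective fiber.

The pair is built from finitely many free $\Gamma$-cells. Therefore taking sections commutes with $C_*$, which gives $C_*(R)\simeq C^*(K,\partial K;\rC(\Psi))^{h\Gamma}$. For the same reason, the norm map from homotopy orbits to homotopy fixed points is an equivalence.
\end{proof}

\begin{proposition}\label{prop:third}
The map $Y_g\rightarrow Y_g'$, $U\mapsto (U,U[2])$, is cubic.
\end{proposition}

\begin{proof}
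By Theorem \ref{thm:calc}(i) and (ii), the map is $n$-connected and $L_U$ is the fiber of $\Emb^{fr}(U,U)\rightarrow T_2$. By (i) with $k=3$, it maps by a $(2n-2)$-connected map to the section space in (iii).

Removing a point from $U$ adds a wedge summand $S^{2n}$. Thus a value of $\Theta$ is the total homotopy fiber of the square obtained from $U\vee S^{2n}\vee S^{2n}$ by collapsing either sphere. By the Hilton--Milnor theorem, its homotopy groups are those of the spheres indexed by basic products that involve both copies of $S^{2n}$. The first of these spheres has dimension $4n-1$, and all others have dimension at least $5n-2$. So the only reduced homology of $\Theta$ below degree $5n-2$ is a copy of $\ZZ$ in degree $4n-1$. It is generated by the Whitehead product of the two linking spheres, which the framing orients.

The fat diagonal in $X_g^3$ has dimension $2n$. Hence the only cohomology of $(U[3],\partial U[3])$ above degree $2n+1$ is $H^{0,3}$, in degree $3n$. It follows that the only homology of
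$$\cN=C^*(U[3],\partial U[3];\rC(\Theta))$$
below degree $2n-2$ is $H^{0,3}$, in degree $n-1$. Lemma \ref{lem:sections} completes the proof.
\end{proof}

\subsection{Intersection forms}
Give $S^{2n+1}$ the $\Sigma_2$-action of the unreduced suspension of the antipodal sphere $S^{2n}$. Call the two poles $0$ and $\infty$, and take $0$ as base point. For $X\simeq X_g$ put
$$\Form(X)=\Map_*^{\Sigma_2}\big((X\times X)/\Delta,\,S^{2n+1}\big),$$
where the quotient is the homotopy cofiber of the diagonal. The source is equivalent to a finite free pointed complex of dimension $2n$, so $\Form(X)$ is connected. Its reduced cohomology is
\begin{equation}\label{eq:coh}
\HH^n(X\times X,\Delta)\cong H^{0,1},\qquad \HH^{2n}(X\times X,\Delta)\cong H^{0,2},
\end{equation}
and zero in other degrees. Let $Z_g$ be the space of pairs $(X,q)$ with $X\in B\aut(X_g)$ and $q\in\Form(X)$.

\begin{proposition}\label{prop:forms}
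The space $Z_g$ satisfies {\rm (O)}, and $\HH_i(B\aut(X_g),Z_g;\ZZ)=0$ for $i\leq 2n$.
\end{proposition}

\begin{proof}
The projection has the section $q=0$. So for each local system $\cT$ on $B\aut(X_g)$,
\begin{equation}\label{eq:split}
\HH_*(Z_g;\cT)\cong \HH_*(B\aut(X_g);\cT)\oplus \HH_*(B\aut(X_g);\cT\otimes\rC(\Form)).
\end{equation}
The map $S^{2n+1}\rightarrow QS^{2n+1}$ is $(4n+1)$-connected. It induces a natural $(2n+1)$-connected map $\Form(X)\rightarrow\Omega^\infty R$, where $R$ is the $1$-connective spectrum of stable equivariant maps. As in the proof of Lemma \ref{lem:sections},
$$C_*(R)\simeq \cN_{h\Sigma_2},\qquad \cN=C^*(X\times X,\Delta)[2n+1].$$
By \eqref{eq:tower}, the local system $\rC(\Form)$ is a finite extension of a $(2n+1)$-connective one and of homotopy orbits of the $\cN^{\otimes j}$, $j\geq 1$. By \eqref{eq:coh}, the homology of $\cN^{\otimes j}$ consists of
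\begin{enumerate}
\item[(a)] $H^{0,2j}$ in degree $j$,
\item[(b)] a sum of copies of $H^{0,2j-1}$ in degree $j+n$,
\item[(c)] groups in degrees at least $j+2n$.
\end{enumerate}

Take $\cT=\ZZ$. By Theorem \ref{thm:aut}, (a) contributes nothing to the second summand of \eqref{eq:split} below degree $j+2n-1$, and (b) and (c) contribute nothing below degree $j+2n$. So this summand vanishes below degree $2n$, which is the second claim.

Now let $\cT$ have odd weight. Only (a) can contribute in degrees below $n$. Since $\cT\otimes H^{0,2j}$ again has odd weight, (O) for $Z_g$ follows from (O) for $B\aut(X_g)$.
\end{proof}

We next define the middle map in \eqref{eq:chain}. For $q\in\Form(X)$, let $K_q$ be the homotopy fiber of $q\colon X\times X\rightarrow S^{2n+1}$ over $\infty$. The meridians from $0$ to $\infty$ give a map $X\times S^{2n}\rightarrow K_q$, which makes $K_q$ an object of $\mathcal{K}_X$.

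Let $(X,K)\in Y_g'$. By \eqref{eq:po} and the meridian homotopy, $\Form(X)$ is equivalent to the space of equivariant maps $(K,\partial K)\rightarrow (S^{2n+1},\infty)$. Under this equivalence a morphism $K\rightarrow K_q$ in $\mathcal{K}_X$ is a path from $q$ to the constant map. The space of pairs $(q,\,K\rightarrow K_q)$ is therefore contractible. So $Y'_g$ is equivalent to the space of quadruples $(X,K,q,\,K\rightarrow K_q)$, and forgetting $K$ defines $Y_g'\rightarrow Z_g$. Geometrically, $q$ is the Pontryagin--Thom collapse onto the normal disk of the diagonal.

\begin{proposition}\label{prop:second}
The map $Y_g'\rightarrow Z_g$ is cubic.
\end{proposition}

\begin{proof}
Let $\Psi$ be the local system on $K$ whose value at a point is the homotopy fiber of $K\rightarrow K_q$ through that point. We first calculate its homology.

Let $\Phi$ be the homotopy fiber of $K\rightarrow X\times X$ over $(x,y)$. It is simply connected by general position. There is a homotopy fibration
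\begin{equation}\label{eq:psi}
\Psi\rightarrow\Phi\rightarrow\Omega S^{2n+1}.
\end{equation}
Let $\Pi\simeq\Omega X$ be the space of paths from $x$ to $y$. Taking homotopy fibers over $(x,y)$ in \eqref{eq:po} shows that $\Phi\cup^h_{\Pi\times S^{2n}}\Pi$ is contractible. This gives a natural isomorphism
$$\widetilde{\HH}_i(\Phi)\cong \HH_{i-2n}(\Pi).$$
Below degree $4n-2$ we find $\ZZ$ in degree $2n$ and $\HH_{n-1}(\Pi)\cong H$ in degree $3n-1$. The generator in degree $2n$ is the linking sphere, which maps to the family of meridians. So the second map in \eqref{eq:psi} is an isomorphism on $\HH_{2n}$. The next homology of $\Omega S^{2n+1}$ lies in degree $4n$. Hence $\Psi$ is $(3n-2)$-connected, and by the Serre exact sequence its only reduced homology below degree $4n-2$ is $H$, in degree $3n-1$.

Every endomorphism of $K$ in $\mathcal{K}_X$ is an equivalence, because it is a homology equivalence by \eqref{eq:po}. Also, all of $\pi_0\aut(X_g)=\GL_g(\ZZ)$ is realized in $\pi_1Y_g$, because embeddings of the $n$-dimensional core exist in each homotopy class and $Y_g$ is connected. Therefore the fiber of $Y_g'\rightarrow Z_g$ over $(X,q)$ is
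$$\Map_{\mathcal{K}_X}(K,K_q)\dquot\Map_{\mathcal{K}_X}(K,K).$$
The map $K\rightarrow K_q$ is $(3n-1)$-connected, and $(K,\partial K)$ has equivariant cohomological dimension $2n$. So the orbit map
$$\Map_{\mathcal{K}_X}(K,K)\rightarrow \Map_{\mathcal{K}_X}(K,K_q)$$
is $(n-1)$-connected, and $Y'_g\rightarrow Z_g$ is $n$-connected. The space $L$ is the homotopy fiber of the orbit map. It is the space of equivariant sections of $\Psi$ that are trivial over $\partial K$.

By \eqref{eq:po}, the cohomology of $(K,\partial K)$ is given by \eqref{eq:coh}. Hence the only homology of
$$\cN=C^*(K,\partial K;\rC(\Psi))$$
below degree $2n-2$ is $H^{0,2}\otimes H=H^{1,2}$, in degree $n-1$. Lemma \ref{lem:sections} completes the proof.
\end{proof}

\subsection{The stable homology of open handlebodies}
Let $A_g$ be the component of $g\in\ZZ$ in $A(*)=K(\Sph)$, and let $e$ be the composite
$$e\colon B\aut(X_g)\rightarrow B\GL_g(\Sph)\rightarrow A_g.$$

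\begin{theorem}\label{thm:open}
The space $Y_g$ satisfies {\rm (O)}, and $\HH_i(A_g,Y_g;\ZZ)=0$ for $i<2n$.
\end{theorem}

\begin{proof}
The space $Z_g$ satisfies (O) by Proposition \ref{prop:forms}. Lemma \ref{lem:cubic} with Propositions \ref{prop:second} and \ref{prop:third} transfers (O) to $Y_g'$ and then to $Y_g$. Together with Theorem \ref{thm:aut}, these results also show that each map in
$$Y_g\rightarrow Y'_g\rightarrow Z_g\rightarrow B\aut(X_g)\rightarrow B\GL_g(\Sph)$$
has vanishing relative integral homology below degree $2n$.

Finally, $A_0$ is the plus construction of $B\GL_\infty(\Sph)$. The homology of $B\GL_g(\Sph)$ stabilizes, by twisted stability with coefficients in the homology of its universal cover \cite{Dw}. So $B\GL_g(\Sph)\rightarrow A_g$ is a homology isomorphism in any given range for large $g$.
\end{proof}

\section{The stable range for $P(M)$}
It remains to identify the fiber and the total space of \eqref{eq:fib}. We fix a disk $D=D^{2n}\subset M_g$.

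\subsection{Morlet's lemma}
For a neatly embedded disk $D^p$ in a $d$-manifold $N$, let $PE(D^p,N)$ be the space of pseudoisotopy embeddings. There is a fibration
$$P(N')\rightarrow P(N)\rightarrow PE(D^p,N),$$
where $N'$ is the complement of a tubular neighborhood of the disk. For $p,q\leq d-3$ we have the following estimates, see \cite{BLR,G1} and \cite[\S2]{GKK}.
\begin{enumerate}
\item[(i)] $PE(D^p,N)$ is $(d-p-3)$-connected.
\item[(ii)] (Morlet's lemma of disjunction.) If $D^q$ is disjoint from $D^p$, then the map $PE(D^p,N\setminus D^q)\rightarrow PE(D^p,N)$ is $(2d-p-q-4)$-connected.
\item[(iii)] For the standard inclusion, $PE(D^p,D^d)$ is $(2d-2p-5)$-connected.
\end{enumerate}
The next proposition is the consequence used in \cite{BM,RW}. We include the argument because the exact range matters here.

\begin{proposition}\label{prop:morlet}
The map $BP(D)\rightarrow BP(M_g)$ is $(2n-3)$-connected. In \eqref{eq:fib}, the group $\pi_1Y_g$ acts trivially on $\HH_i(BP(M_g))$ for $i\leq 2n-3$.
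\end{proposition}

\begin{proof}
The complement of the standard $D^{n-1}$ in $D^{2n}$ is $S^n\times D^n$. In the sequence
$$P(D)\rightarrow P(S^n\times D^n)\rightarrow P(D^{2n})$$
the composite is an equivalence, and the second map is $(2n-3)$-connected by (iii). So the first map is $(2n-4)$-connected. Equivalently, $PE(*\times D^n,S^n\times D^n)$ is $(2n-4)$-connected.

We obtain $M_g$ from $D$ by attaching $2g$ handles of index $n$ and then a top handle. Each $n$-handle forms a copy of $S^n\times D^n$ with $D$. Applying (ii) to the cocores of the handles attached earlier, we see that the space $PE$ of each new cocore is $(2n-4)$-connected. For the top handle the same holds by (i). This proves the first claim.

An element of $\pi_1Y_g$ acts on the fiber of \eqref{eq:fib2} through conjugation by an orientation preserving diffeomorphism of $V$. After an isotopy, this diffeomorphism is the identity on the part of a collar that lies over $D$. It then commutes with all diffeomorphisms supported there. So it acts trivially on the image of $\HH_*(BP(D))$, which is everything in degrees at most $2n-3$.
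\end{proof}

\subsection{The total space}
Let $\cM_g^D=\Fr_D(V)\dquot\Diff_D(V)$, where framings and diffeomorphisms are fixed near $D$. This space is connected for the same reason as $\cM_g$. The following is the case of framings in \cite[Theorem A*]{BP}, combined with the stability theorem \cite[Theorem 8.1]{P}.

\begin{theorem}[Botvinnik, Perlmutter]\label{thm:BP}
Let $n\geq 4$. For each $i$ and all large $g$ there is an isomorphism $\HH_i(\cM_g^D;\ZZ)\cong \HH_i(Q_0S^0;\ZZ)$.
\end{theorem}

Let $\eta\colon QS^0\rightarrow A(*)$ be the unit map, and let $F$ be its homotopy fiber. We need three facts about $\eta$.
\begin{enumerate}
\item[(A1)] The map $\eta$ has a homotopy retraction, and $F\simeq B\cP(*)$ \cite{WJR}. The space $F$ is simply connected by Cerf's theorem \cite{C}.
\item[(A2)] The homotopy groups of $A(*)$, and hence of $F$, are finitely generated \cite{Dw}.
\item[(A3)] For a bundle of compact smooth manifolds over $B$, the A-theory Euler characteristic $\chi\colon B\rightarrow A(*)$ lifts through $\eta$ up to homotopy \cite[\S8]{DWW}.
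\end{enumerate}

By Theorem \ref{thm:igusa} we may fix $r$ so that $P(D^{2n+r})\rightarrow\cP(D^{2n})$ is $2n$-connected. We apply (A3) to the universal bundle with fiber $V\times I^r$. Additivity and \eqref{eq:EX} give $\chi\simeq 1+(-1)^ne$. Since $\eta$ is an infinite loop map, $e$ lifts as well. Choose a lift $t$ and a homotopy that fills the right hand square of the diagram
\begin{equation}\label{eq:main}
\vcenter{\xymatrix{
\cM_g\ar[r]\ar[d] & B\Diff(V)\ar[r]\ar[d] & B\Diff(V\times I^r)\ar[r]^-t\ar[d] & Q_gS^0\ar[d]^-\eta\\
Y_g\ar[r] & B\Diff(U)\ar[r] & B\aut(U\times\RR^r)\ar[r]^-e & A_g.}}
\end{equation}
Here $\RR^r$ stands for the interior of $I^r$, and the middle horizontal maps take the product with the identity.

\begin{proposition}\label{prop:total}
$\HH_i(Q_gS^0,\cM_g;\ZZ)=0$ for $i<2n$.
\end{proposition}

\begin{proof}
Let $\operatorname{Conf}_g$ be the space of unordered configurations of $g$ little disks in $D$. Attaching a framed copy of $V_1$ along each little disk in the top face of $D\times I$ defines a map $\operatorname{Conf}_g\rightarrow\cM_g^D$. Its composite with $e$ is
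$$\operatorname{Conf}_g\rightarrow B\Sigma_g\xrightarrow{\,b\,}Q_gS^0\xrightarrow{\,\eta\,}A_g,$$
where $b$ is the Barratt--Priddy--Quillen map. Since $\eta$ has a retraction, the restriction of $t$ to $\operatorname{Conf}_g$ is homotopic to that of $b$.

The map $\operatorname{Conf}_g\rightarrow B\Sigma_g$ is $(2n-1)$-connected, and $b$ is a homology isomorphism in any given range for large $g$. Hence
$$t_*\colon\HH_i(\cM_g^D)\rightarrow\HH_i(Q_gS^0)$$
is onto for $i<2n$. By Theorem \ref{thm:BP} it is a surjection between isomorphic finitely generated abelian groups, so it is an isomorphism. Thus $\HH_i(Q_gS^0,\cM_g^D)=0$ for $i<2n$.

It now suffices to show that $\HH_i(\cM_g,\cM_g^D)=0$ for $i<2n$. The homotopy fiber of $\cM_g^D\rightarrow\cM_g$ is the space of points of $M_g$ with a tangent frame and a path from this frame, extended by the outward normal, to the given framing. In other words, it is the homotopy fiber of the Gauss map $M_g\rightarrow S^{2n}$. Its only reduced homology below degree $2n-1$ is $\HH_n(M_g)$, and Poincar\'e duality gives an exact sequence
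$$0\rightarrow H^{0,1}\rightarrow \HH_n(M_g)\rightarrow H^{1,0}\rightarrow 0.$$
The space $\cM_g$ satisfies (O), by Theorem \ref{thm:open}, Proposition \ref{prop:morlet} and the Serre spectral sequence of \eqref{eq:fib}. So for $i<2n$,
$$\HH_i(\cM_g,\cM_g^D)\cong\HH_{i-n-1}(\cM_g;\HH_n(M_g))=0.\qedhere$$
\end{proof}

\subsection{Comparison of fibers}
We can now prove the main theorem for disks.

\begin{theorem}\label{thm:disk}
For $n\geq 4$, the map $P(D^{2n})\rightarrow\cP(D^{2n})$ is $(2n-4)$-connected.
\end{theorem}

\begin{proof}
Fix $g$ so large that Theorem \ref{thm:open} and Proposition \ref{prop:total} hold for integral homology in the stated degrees. The outer rectangle of \eqref{eq:main} induces a map of vertical homotopy fibers $BP(M_g)\rightarrow F$. We claim that
\begin{equation}\label{eq:claim}
\HH_i(F,BP(M_g))=0\qquad\text{for } i\leq 2n-3.
\end{equation}

Let $E$ be the homotopy pullback of $Y_g\rightarrow A_g\leftarrow Q_gS^0$. The group $\pi_1A_g$ acts trivially on $\HH_*(F)$, because $\eta$ is an infinite loop map with connected fiber. So Theorem \ref{thm:open} and the relative Serre spectral sequence give $\HH_i(Q_gS^0,E)=0$ for $i<2n$. By Proposition \ref{prop:total}, it follows that $\HH_i(E,\cM_g)=0$ for $i\leq 2n-2$.

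Both $E$ and $\cM_g$ fiber over $Y_g$. Suppose \eqref{eq:claim} first fails in degree $i\leq 2n-3$. Then $\HH_i(E,\cM_g)$ is the group of $\pi_1Y_g$-coinvariants of $\HH_i(F,BP(M_g))$. By Proposition \ref{prop:morlet}, this non-zero module is an extension of two trivial modules, so its coinvariants are non-zero. This contradiction proves \eqref{eq:claim}.

The spaces $BP(D)$ and $F$ are simply connected \cite{C}. By \eqref{eq:claim} and Proposition \ref{prop:morlet}, the composite
$$\tau\colon BP(D)\rightarrow BP(M_g)\rightarrow F$$
is therefore $(2n-3)$-connected.

Next we show that $\tau$ factors through $B\sigma^r$. Let $D_+\subset V$ be the part of a collar that lies over $D$. Let
$$G\subset\Diff(V),\qquad G'\subset\Diff(V\times I^r)$$
be the subgroups supported in $D_+$ and in $D_+\times I^r$. Then $G=P(D)$. Straightening corners identifies $G'$ with $P(D^{2n+r})$ and $\varphi\mapsto\varphi\times\mathrm{id}$ with $\sigma^r$. Let $G_\circ\subset\Diff(U)$ and $G_\circ'\subset\aut(U\times\RR^r)$ be the submonoids of diffeomorphisms and of self-equivalences, respectively, that are supported in the same sets. Both are contractible, the first by translation to infinity and the second by convexity. The commutative square
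$$\xymatrix{BG\ar[r]\ar[d] & BG'\ar[d]\\ BG_\circ\ar[r] & BG_\circ'}$$
maps to the middle square of \eqref{eq:main}. Passing to vertical homotopy fibers gives a factorization
$$\tau\colon BP(D^{2n})\xrightarrow{B\sigma^r}BP(D^{2n+r})\xrightarrow{\ \tau'\ }F.$$

For $i\leq 2n-3$ the map $\tau'$ is onto on $\pi_i$, because $\tau$ is. By the choice of $r$, (A1) and (A2), its source and target have isomorphic finitely generated homotopy groups in these degrees. So $\tau'$ is an isomorphism on $\pi_i$ for $i\leq 2n-3$. Hence $B\sigma^r$ is $(2n-3)$-connected and $\sigma^r$ is $(2n-4)$-connected. The theorem follows from the choice of $r$.
\end{proof}

The step from disks to other manifolds is provided by \cite[Corollary B]{GKK}.

\begin{theorem}[Goodwillie, Krannich, Kupers]\label{thm:GKK}
Let $M$ be a compact simply connected spin manifold of dimension $d\geq 5$, and let $D^d\subset M$ be a disk. Then
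$$\pi_i(P(D^d\times I),P(D^d))\rightarrow\pi_i(P(M\times I),P(M))$$
is an isomorphism for $i<d-2$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:GKK} to each of the manifolds $M\times I^s$. Induction on $s$, using the exact sequences of triples and the five lemma, shows that
$$\pi_i(P(D^d\times I^s),P(D^d))\rightarrow\pi_i(P(M\times I^s),P(M))$$
is an isomorphism for $i\leq d-4$ and all $s$. In the colimit over $s$ the source vanishes by Theorem \ref{thm:disk}. So $P(M)\rightarrow\cP(M)$ is $(d-4)$-connected, and the statement about $\Wh(M)$ follows from \eqref{eq:wald}.
\end{proof}

We close with the limits of the method. The parity of $d$ is imposed by Theorem \ref{thm:BP}, which concerns handlebodies of odd dimension. To obtain the injectivity missing in Remark \ref{rmk:odd} by our approach, one would need its analog for handlebodies of even dimension. The bound $d-4$ comes from Morlet's lemma. Shortly after that degree, tensor powers of weight zero also appear in the fibers of \eqref{eq:chain}, and Theorem \ref{thm:GL} no longer removes them. We do not know whether Theorem \ref{thm:main} remains true with a larger bound.

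\end{document}
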